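\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}\,}
\renewcommand{\P}{{\cal P}}
\newcommand{\X}{{\cal X}}
\newcommand{\Y}{{\cal Y}}
\newcommand{\En}{{\cal E}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Var}{{\rm Var}\,}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\co}{{\rm co}}
\newcommand{\inte}{{\rm int}\,}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf The fluctuation exponent of convex hull peeling in the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{{\em 2020 Mathematics Subject Classification.} Primary 60D05, Secondary 60K35, 52A22.}

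\begin{abstract}
Peel a sample of $n$ uniform points in a disc by repeatedly deleting the vertices of its convex hull. The number of layers is known to be of order $n^{2/3}$. We show that its variance is of order $n^{1/3}$, up to powers of $\log n$, for both Poisson and binomial input. With the same logarithmic corrections, the convex depth of every point differs from its mean by at most the fourth root of that mean, and away from the center the layers are circular to within the typical distance between sample points.
\end{abstract}

\section{Introduction}

Let $\X\subset\R^2$ be finite and let $\co(\X)$ be its convex hull. The {\em convex hull peeling} of $\X$ is the decreasing sequence
$$
K_1(\X):=\co(\X),\qquad K_{j+1}(\X):=\co(\X\cap\inte K_j(\X)).
$$
The boundaries of the non-empty $K_j(\X)$ are the {\em convex layers}. Let $L(\X)$ be their number and let $D(z,\X):={\rm card}\{j\geq1: z\in K_j(\X)\}$ be the {\em convex depth} of $z$, so that $L(\X)=\max_z D(z,\X)$. Let $B_r$ be the closed disc of radius $r$ centered at the origin. Given a Poisson point process $\P_\la$ of intensity $\la$, put $L_\la:=L(\P_\la\cap B_1)$ and $D_\la(z):=D(z,\P_\la\cap B_1)$.

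The first layer is well understood. R\'enyi and Sulanke \cite{RS} found its mean number of vertices, and Groeneboom \cite{Gr} obtained the variance and a central limit theorem. Calka and Yukich \cite{CY}, using the paraboloid hull process of \cite{CSY}, determined variance asymptotics for the face numbers in all smooth convex bodies. In the ball, Calka and Quilan \cite{CQ} extended this theory to the $j$th layer, with $j$ fixed. These results rest on localization at the scale of a single face, which is lost when $j$ grows with $\la$.

Much less is known about the whole peeling, which has long been used to order multivariate data \cite{Bar}. Dalal \cite{Da} showed that the mean number of layers of $n$ planar points is of order $n^{2/3}$. Calder and Smart \cite{CS} proved that $\la^{-2/3}D_\la$ has a deterministic limit, whose level sets move by affine curvature. A key step of their proof bounds the fluctuations at depth $t$, in a parabolic model, by $t^{1/2}$ up to logarithms. For $L_\la$ this exponent corresponds to a variance of at most $\la^{2/3+o(1)}$. Our main result is that the true exponent is $1/4$.

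Events indexed by $\la$ hold {\em with overwhelming probability} (w.o.p.) if their complements have probability $O(\la^{-A})$ for every $A>0$. We use the same term for other large parameters. The letters $C,c$ denote positive absolute constants whose values may change from line to line.

\begin{theo}\label{Th1}
For all large $\la$ we have
\begin{equation}\label{main1}
\la^{1/3}(\log\la)^{-C}\leq \Var L_\la\leq \la^{1/3}(\log\la)^{C}.
\end{equation}
Moreover, w.o.p.\ we have $|L_\la-\E L_\la|\leq\la^{1/6}(\log\la)^C$ and, simultaneously for all $z\in B_1$,
\begin{equation}\label{main2}
|D_\la(z)-\E D_\la(z)|\leq (1+\E D_\la(z))^{1/4}(\log\la)^{C}.
\end{equation}
\end{theo}

The next result describes the shape of the layers.

\begin{theo}\label{Th2}
There is a constant $C$ such that, with $\epsilon_\la:=\la^{-1/2}(\log\la)^C$, the following holds w.o.p.\ for all $j$ and all $r>\epsilon_\la^{3/4}$. If $K_j(\P_\la\cap B_1)$ has a point at distance $r$ from the origin, then it contains the disc of radius $(r^{4/3}-\epsilon_\la)^{3/4}$ centered at the origin.
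\end{theo}

Thus every layer not contained in a fixed neighborhood of the center lies in an annulus of width $\la^{-1/2}(\log\la)^C$. The lower bound in \eqref{main1} could be due solely to the randomness of the sample size. Our third result shows that it is not.

\begin{theo}\label{Th3}
Theorems \ref{Th1} and \ref{Th2} remain true, with $\la$ replaced by $n$, for a sample $\X_n$ of $n$ i.i.d.\ uniform points in $B_1$. In particular $\Var L(\X_n)=n^{1/3+o(1)}$.
\end{theo}

\noindent{\em Remarks.}

(i) {\em Related work.} We know of no earlier fluctuation bound for convex peeling with an exponent below $1/2$. The exponent $1/4$ is that of the Edwards--Wilkinson equation \cite{EW} in one space dimension. Theorem \ref{Th2} is an analog of the logarithmic roundness of internal DLA \cite{AG,JLS}, though the proofs are unrelated.

(ii) {\em The method.} We express the influence of a sample point through a random walk running backwards through the layers. Such walks were used by Chatterjee \cite{Ch} to prove superconcentration for lattice growth models. Here the walk is a martingale and acts on distribution functions by orthogonal projections, which gives a discrete form of Tanaka's bound on the local time of two independent copies. The main difficulty is that the steps of the walk depend on the local curvature of the layers, for which there is no useful a priori bound. We show that the maximal slope of the re-scaled layers is controlled by its own $3/4$th power.

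(iii) {\em Scope.} By affine invariance the results hold in ellipses. We do not treat other convex bodies or higher dimensions. We also do not remove the logarithms or prove a central limit theorem.

\medskip

Section 2 defines a periodic paraboloid peeling process and states a general fluctuation bound for it, Theorem \ref{Th4}. Section 3 uses polar and scaling transformations to trap the layers in a disc between two such processes. Section 4 is the technical core: it contains a weighted Poincar\'e inequality and the energy estimates for the backward walk. Theorems \ref{Th4}, \ref{Th1} and \ref{Th2} are proved in Section 5, and Theorem \ref{Th3} in Section 6.

\section{Paraboloid peeling and a general result}

Let $N$ be a large integer and $\T:=\R/N\Z$. Functions and point sets on $\T$ are identified with their periodic extensions. Fix $T\leq N^3$ and deterministic parameters
$$
1\leq\ka_1\leq\cdots\leq\ka_T\leq40,\qquad \mu_1,\ldots,\mu_T\in[1,40].
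$$
Let $\eta_1,\ldots,\eta_T$ be independent Poisson point processes on $\T\times(0,\infty)$ with intensities $\mu_1,\ldots,\mu_T$. The coordinates of $(x,e)\in\eta_j$ are called its {\em site} and its {\em height}.

\begin{defn}\label{def}
Put $h_0:=0$. For $1\leq j\leq T$, let $h_j$ be the largest function on $\R$ such that $h_j(x)+\ka_jx^2/2$ is convex and
$$
h_j(x)\leq h_{j-1}(x)+e\quad\mbox{ for all }(x,e)\in\eta_j .
$$
We call $(h_j)_{j\le T}$ the paraboloid peeling process.
\end{defn}

The graph of $h_1$ bounds a periodic version of the paraboloid hull process of \cite{CSY,CY}. Each later layer is built from new points placed above the previous one. Non-periodic parabolic peelings appear in \cite{CS,CQ}.

We record some immediate properties. The function $h_j$ is $N$-periodic and the law of $(h_j)$ is translation invariant. We have $h_j\geq h_{j-1}$, because $h_{j-1}$ satisfies the conditions defining $h_j$. The function $h_j(x)+\ka_jx^2/2$ is piecewise linear. Its break points form a finite non-empty set $V_j\subset\T$ of {\em vertices}. Each $v\in V_j$ is the site of a point of $\eta_j$ of height $e_v=h_j(v)-h_{j-1}(v)$, and a.s.\ the constraints given by all other points are strict. The intervals between consecutive vertices are the {\em edges}; on them $h_j''=-\ka_j$. Bounds on derivatives always refer to both one-sided derivatives. Periodicity and $h_j''\geq-40$ give $|h_j'|\leq40N$.

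\begin{theo}\label{Th4}
The following hold as $N\to\infty$, uniformly in $T$ and in the parameters. W.o.p., for all $1\leq t\leq T$ and $x\in\T$,
\begin{align}
|h_t'(x)|+h_t(x)-h_{t-1}(x)&\leq(\log N)^C,\label{gen1}\\
|h_t(x)-\E h_t(0)|&\leq\big(t^{1/4}+(t/N)^{1/2}\big)(\log N)^C.\label{gen2}
\end{align}
Moreover, for all large $N$ and $1\leq t\leq T$,
\begin{equation}\label{gen3}
(\log N)^{-C}\leq\E[h_t(0)-h_{t-1}(0)]\leq(\log N)^C .
\end{equation}
\end{theo}

Along an edge, $h_j'$ decreases by at least the length of that edge. Hence \eqref{gen1} also bounds the edge lengths.

\section{Polar and scaling transformations}

From now on $\P$ is a rate one Poisson point process on $\R^2$. Put $K_j^\rho:=K_j(\P\cap B_\rho)$, $K_0^\rho:=B_\rho$ and $q:=100/101$. In this section we deduce the following lemma from Theorem \ref{Th4}.

\begin{lemm}\label{block}
For all large $\rho$ there are an integer $T$ and deterministic radii $\rho=r_0>r_1>\cdots>r_T$ satisfying
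$$
r_T<q\rho\leq r_{T-1},\qquad \rho^{4/3}(\log\rho)^{-C}\leq T\leq\rho^{4/3}(\log\rho)^{C},
$$
and such that w.o.p., for all $j\leq T$,
$$
B_{r_j-s_j}\subset K_j^\rho\subset B_{r_j+s_j},\qquad s_j:=j^{1/4}\rho^{-1/3}(\log\rho)^C .
$$
\end{lemm}

\noindent{\bf 3.1. Peeling in polar coordinates.}
Given $K_1^\rho,\ldots,K_{j-1}^\rho$, the points of $\P$ interior to $K_{j-1}^\rho$ form a rate one Poisson process there. This follows by induction from the multivariate Mecke formula \cite[Theorem 4.4]{LP}: a finite set in convex position is the vertex set of the sample exactly when no sample point lies outside its hull, and this condition does not involve the points inside. We may therefore construct each layer from a new independent sample.

We describe a convex body having the origin in its interior by its {\em gauge} $g(\theta):=\rho/r(\theta)$, where $r$ is the radial function. A positive continuous $2\pi$-periodic function is a gauge if and only if $g''+g\geq0$ in the sense of distributions. We use the maximum principle: if $g''+g\geq0\geq f''+f$ on an interval of length less than $\pi$, and $g\leq f$ at its endpoints, then $g\leq f$ on the interval.

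Let $\zeta_1,\zeta_2,\ldots$ be independent Poisson processes of intensity $\rho^2$ on $(\R/2\pi\Z)\times(0,\infty)$, and put $g_0:=1$. Given the gauge $g_{j-1}$ of the $(j-1)$th hull, send $(\theta,a)\in\zeta_j$ to the point with angle $\theta$ and radius $\rho/\gamma$, where
\begin{equation}\label{gamma}
\gamma=\gamma(\theta,a):=(g_{j-1}(\theta)^{-2}-2a)^{-1/2}.
\end{equation}
Points for which the bracket is not positive are discarded. The area element is $\rho^2\,da\,d\theta$, so the image is a rate one Poisson process in the $(j-1)$th hull. Its convex hull is the $j$th hull, whose gauge is denoted by $g_j$. This constructs $(K_j^\rho)$ in law for as long as the origin remains an interior point.

\medskip

\noindent{\bf 3.2. The re-scaled process.}
We linearize this recursion around a deterministic circle. Put $u_0:=0$ and $\bar g_j:=1+\E u_j(0)$. Given $u_{j-1}$, let $u_j$ be the largest function such that
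$$
u_j''\geq-\bar g_{j-1},\qquad u_j(\theta)\leq u_{j-1}(\theta)+\bar g_{j-1}^{\,3}\,a\quad\mbox{ for all }(\theta,a)\in\zeta_j .
$$
We continue while $\bar g_{j-1}\leq1.01$ and $j\leq N^3$, where $N:=\lceil\rho^{2/3}\rceil$. Change variables by
$$
x=\frac{N\theta}{2\pi},\qquad e=N^2\bar g_{j-1}^{\,3}\,a,\qquad h_j(x)=N^2u_j(\theta).
$$
Then $(h_j)$ is a paraboloid peeling process with
$$
\ka_j=4\pi^2\bar g_{j-1},\qquad \mu_j=2\pi\rho^2N^{-3}\bar g_{j-1}^{\,-3}.
$$
For large $\rho$ these parameters lie in $[1,40]$, and $\ka_j$ is non-decreasing. By \eqref{gen3}, the first index $T$ with $\bar g_T>1.01$ exists and satisfies the bounds in Lemma \ref{block}. Put $r_j:=\rho/\bar g_j$.

\medskip

\noindent{\bf 3.3. Proof of Lemma \ref{block}.}
Fix $1\leq t\leq T$ and put $w:=t^{1/4}N^{-2}(\log N)^C$, which tends to zero. By Theorem \ref{Th4} and the bound on $T$, w.o.p.\ we have for all $j\leq t$
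$$
|1+u_j-\bar g_j|\leq w,\qquad 0\leq u_j-u_{j-1}\leq w,\qquad 0\leq\bar g_j-\bar g_{j-1}\leq w,
$$
and all edges of $u_j$ have length less than $\pi$. We work on this event. Put $\delta:=100w$ and $g_j^\pm:=1+(1\pm\delta)u_j$. We claim that
\begin{equation}\label{sand}
g_j^-\leq g_j\leq g_j^+,\qquad 0\leq j\leq t .
\end{equation}
This is clear for $j=0$. Assume it for $j-1$ and write $\bar g:=\bar g_{j-1}\geq1$. Since $0\leq u_{j-1}\leq u_j\leq0.02$, the functions $g_{j-1}^\pm$, $g_j^\pm$ and $g_{j-1}$ all differ from $\bar g$ by at most $4w$.

Let $(\theta,a)\in\zeta_j$ give a vertex of $u_j$. Then $\bar g^3a=u_j(\theta)-u_{j-1}(\theta)\leq w$, so that $2ag_{j-1}(\theta)^2\leq3w$. Since $\partial\gamma/\partial a=\gamma^3$, we get from \eqref{gamma}
$$
\gamma\leq g_{j-1}(\theta)+a\,g_{j-1}(\theta)^3(1-3w)^{-3/2}\leq g_{j-1}^+(\theta)+(1+\delta)\bar g^3a=g_j^+(\theta).
$$
The angular gaps between these points are less than $\pi$. Hence the origin is interior to the $j$th hull, and $g_j\leq g_j^+$ at the vertices of $u_j$. On each edge $(g_j^+)''=-(1+\delta)\bar g\leq-g_j^+$, so the maximum principle gives $g_j\leq g_j^+$ everywhere.

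In the other direction, $(g_j^-)''\geq-(1-\delta)\bar g\geq-g_j^-$, so $g_j^-$ is the gauge of a convex body. This body contains all points of the $j$th sample, because
$$
\gamma\geq g_{j-1}(\theta)+a\,g_{j-1}(\theta)^3\geq g_{j-1}^-(\theta)+(1-\delta)\bar g^3a\geq g_j^-(\theta).
$$
Thus $g_j\geq g_j^-$, which proves \eqref{sand}.

It follows that $|g_t-\bar g_t|\leq3w$. The radial function of the $t$th hull therefore differs from $r_t$ by at most $3\rho w\leq s_t$. A union bound over $t$ finishes the proof. \qed

\section{Properties of the paraboloid peeling process}

We return to the setting of Section 2, with $N$ large. Write $\|W\|_p:=(\E|W|^p)^{1/p}$, and put
$$
Z_j:=1+\max_{i\leq j}\sup_x|h_i'(x)|,\qquad Z:=Z_T,\qquad m_j:=\lceil Z_{j-1}^{1/2}\rceil\leq N .
$$
Note that $m_j$ is non-decreasing in $j$ and depends only on $\eta_1,\ldots,\eta_{j-1}$.

\medskip

\noindent{\bf 4.1. Regularity of the input.}
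Let $U$ be the least integer $u\geq1$ with the following two properties.

\begin{itemize}
\item[(R1)] For all $j\leq T$ and all integers $i$ and $1\leq m\leq N$, the box $[\frac im,\frac{i+1}m]\times(0,um]$ contains at least two points of $\eta_j$.
\item[(R2)] For all integers $i$ and $1\leq k\leq100uN$, among any $u$ consecutive processes $\eta_j$ at least one has no point in $[\frac{i-1}k,\frac{i+2}k]\times(0,k]$.
\end{itemize}
A single requirement in (R1) fails with probability at most $(1+u)e^{-u}$, and one in (R2) with probability at most $(1-e^{-120})^u$. By periodicity there are at most $Cu^2N^6$ requirements. Hence $P[U>u]\leq CN^6e^{-cu}$, and
\begin{equation}\label{U}
\|U\|_p\leq Cp,\qquad p\geq\log N .
\end{equation}
Put $k_j:=100\,Um_j$.

\begin{lemm}\label{thick}
Let $\tilde h_j$ be obtained from $h_{j-1}$ as in Definition \ref{def}, after deleting at most one point of $\eta_j$. Then
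$$
0\leq\tilde h_j-h_{j-1}\leq k_j,\qquad |\tilde h_j'|\leq Z_{j-1}+k_j+20 .
$$
In particular $e_v\leq k_j$ for all $v\in V_j$.
\end{lemm}

\noindent{\em Proof.} Put $m:=m_j$ and fix $x$. By (R1) there remain points of height at most $Um$ at sites $x_1\leq x\leq x_2$, both within $2/m$ of $x$. Since $\tilde h_j''\geq-40$ and $Z_{j-1}\leq m^2$,
$$
\tilde h_j(x)\leq\max_{i=1,2}\tilde h_j(x_i)+80\leq h_{j-1}(x)+2Z_{j-1}/m+Um+80\leq h_{j-1}(x)+k_j .
$$
Consequently $|\tilde h_j(x\pm1)-\tilde h_j(x)|\leq Z_{j-1}+k_j$. The bound on the derivative follows from $\tilde h_j(x\pm1)\geq\tilde h_j(x)\pm\tilde h_j'(x)-20$. \qed

Together with \eqref{U}, this shows that $\sup_x h_T(x)$ has moments of all orders.

\medskip

\noindent{\bf 4.2. Derivatives and the backward walk.}
Fix $1\leq t\leq T$ and a deterministic finite signed measure $\nu$ on $\T$, with total variation $|\nu|$. We study
$$
\Phi:=\int h_t\,d\nu .
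$$
For $v\in V_j$ let $\phi_v$ be the function on $\T$ which is linear on each edge of $h_j$, equals $1$ at $v$, and vanishes at the other vertices. Define signed measures by
$$
\nu_{t+1}:=\nu,\qquad \nu_j:=\sum_{v\in V_j}\Big(\int\phi_v\,d\nu_{j+1}\Big)\delta_v,\quad 1\leq j\leq t .
$$
Clearly $|\nu_j|\leq|\nu|$. We write $\nu_j(v)$ for $\nu_j(\{v\})$.

We have $h_j=\sum_{v\in V_j}(h_{j-1}(v)+e_v)\phi_v+\psi_j$, where $\psi_j$ depends only on $V_j$ and $\ka_j$. Almost surely, a small change in the height of one point changes none of the sets $V_j$. Therefore, a.s.,
\begin{equation}\label{deriv}
\frac{\partial\Phi}{\partial e_v}=\nu_j(v),\qquad v\in V_j,\ j\leq t .
\end{equation}
The map $h_{j-1}\mapsto h_j$ is monotone and commutes with the addition of constants. Hence $\Phi$ is $|\nu|$-Lipschitz in the height of each point.

Let $G_{t+1}$ be a distribution function of the periodic extension of $\nu$. Let $P_j$ be the operator which replaces a function by its average on each edge of $h_j$, and put $G_j:=P_jG_{j+1}$. The jump of $G_j$ at $v\in V_j$ is the difference of the averages of $G_{j+1}$ over the two adjacent edges. Integration by parts shows that it equals $\nu_j(v)$. So $G_j$ is a distribution function of $\nu_j$. The differences $G_{j+1}-G_j$ are periodic, and we define the {\em energy}
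$$
\En:=\sum_{j=1}^t\|G_{j+1}-G_j\|^2 ,
$$
where $\|\cdot\|$ is the norm of $L^2(\T)$.

\begin{lemm}\label{energy}
(a) If $\nu=\delta_x-\delta_{x+1}$, then $\En\leq1$.

\noindent(b) If $\nu=\delta_x$, then $\En\leq16Z^2(t^{1/2}+t/N)$.
\end{lemm}

\noindent{\em Proof.} On $L^2(\T)$ the operator $P_j$ is an orthogonal projection. In case (a) we may take for $G_{t+1}$ the periodic indicator function of $[x,x+1)$. Then $\|G_{j+1}-G_j\|^2=\|G_{j+1}\|^2-\|G_j\|^2$, and the sum telescopes.

In case (b) take $G_{t+1}(y):=\lfloor(y-x)/N\rfloor$. Put $\iota(y):=(y-x)/N$, $F_j:=G_j-\iota$ and $Q_j:=I-P_j$. The functions $F_j$ and $Q_j\iota$ are periodic, and
$$
F_j=P_jF_{j+1}-Q_j\iota,\qquad G_{j+1}-G_j=Q_jF_{j+1}+Q_j\iota .
$$
The first decomposition is orthogonal, so
$$
\|Q_jF_{j+1}\|^2=\|F_{j+1}\|^2-\|F_j\|^2+\|Q_j\iota\|^2 .
$$
All edges have length at most $\ell:=2Z$, whence $\|Q_j\iota\|^2\leq\ell^2/N$. Summing over $j$ gives
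\begin{equation}\label{tele}
\En\leq2(\|F_{t+1}\|^2-\|F_1\|^2)+4t\ell^2/N .
\end{equation}

Keep the layers fixed and consider the following walk on $\R$, started at $x$. For $j=t,t-1,\ldots,1$ it jumps to one of the endpoints of the edge of $h_j$ containing it, with the probabilities which make the mean displacement zero. Let $M$ be its final position and let ${\bf E}$ denote expectation over the walk. This is a martingale with steps at most $\ell$, so ${\bf E}M=x$ and ${\bf E}|M-x|\leq\ell t^{1/2}$. By construction $G_1(y)={\bf E}\lfloor(y-M)/N\rfloor$. Hence both $F_1$ and $F_{t+1}$ take values in $[-1,0]$, and
$$
\|F_{t+1}\|^2-\|F_1\|^2\leq2\int_0^N|G_{t+1}-G_1|\,dy\leq2\,{\bf E}|M-x|\leq2\ell t^{1/2}.
$$
Inserting this in \eqref{tele} proves (b). \qed

\noindent{\bf 4.3. A weighted Poincar\'e inequality.}
The energy sees little of two nearby vertices carrying opposite masses. We therefore need a Poincar\'e inequality which gives small weight to such vertices. For $v\in V_j$ let $X_v$ and $Y_v$ be the lengths of the edges to the left and to the right of $v$, and put
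$$
\omega_v:=\min(X_v,Y_v,1/m_j).
$$
Let $\tilde h_j$ be obtained by deleting the point $(v,e_v)$, and put $e_v^*:=\tilde h_j(v)-h_{j-1}(v)$. If $e_v$ is replaced by any $e\in(0,e_v^*)$, then $v$ is still a vertex. Denote the resulting quantities by $X_v(e)$, $Y_v(e)$ and $\omega_v(e)$. Define
$$
\Theta_v:=\int_0^{e_v^*}\frac{de}{\omega_v(e)},\qquad
\Gamma:=\sum_{j=1}^t\sum_{v\in V_j}e_v\,\Theta_v\,\omega_v\,\nu_j(v)^2 .
$$

\begin{lemm}\label{theta}
For all $v\in V_j$ we have $\Theta_v\leq CUm_j^2$.
\end{lemm}

\noindent{\em Proof.} Put $\tilde H(x):=\tilde h_j(x)+\ka_jx^2/2$. Insert the point $(v,e)$, and let $s(e)$ be the left derivative at $v$ of the resulting convex function. The function $s$ is non-decreasing and Lipschitz. When $X_v(e)\leq1$, the left neighbor of $v$ is not a periodic copy of $v$, so $s'(e)=1/X_v(e)$ for a.e.\ such $e$. For these $e$, the line through $v$ and its left neighbor lies below $\tilde H$ and touches it at that neighbor. So $s(e)$ is a subgradient of $\tilde H$ at a point of $[v-1,v]$. By Lemma \ref{thick}, all subgradients on $[v-1,v]$ lie in an interval of length $C(Z_{j-1}+k_j)$. Thus
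$$
\int_0^{e_v^*}\frac{{\bf 1}(X_v(e)\leq1)}{X_v(e)}\,de\leq C(Z_{j-1}+k_j).
$$
The same bound holds for $Y_v$. Since $e_v^*\leq k_j$, we get $\Theta_v\leq m_jk_j+C(Z_{j-1}+k_j)\leq CUm_j^2$. \qed

\begin{lemm}\label{poinc}
If $p\geq2$ is a power of $2$, then $\|\Phi-\E\Phi\|_p\leq p\,\|\Gamma^{1/2}\|_p$.
\end{lemm}

\noindent{\em Proof.} Let $\Psi:=f(\Phi)$, where $f$ is continuously differentiable and of polynomial growth. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} states that
\begin{equation}\label{PI}
\Var\Psi\leq\sum_{j=1}^t\mu_j\int_\T\int_0^\infty\E(\Psi_{j,x,e}-\Psi)^2\,de\,dx ,
\end{equation}
where $\Psi_{j,x,e}$ is the value of $\Psi$ after $(x,e)$ is added to $\eta_j$.

Fix $j$, $x$ and the configuration, and put $e^*:=h_j(x)-h_{j-1}(x)$. For $e\geq e^*$ we have $\Psi_{j,x,e}=\Psi$. For $e<e^*$ the site $x$ is a vertex of the new configuration. Let $\omega(e)$ and $\Theta$ be its weights, and note that $\Theta$ does not depend on $e$. By the Cauchy--Schwarz inequality,
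$$
(\Psi_{j,x,e}-\Psi)^2\leq\Theta\int_e^{e^*}\omega(b)\,(\partial_b\Psi_{j,x,b})^2\,db .
$$
Integration over $e\in(0,e^*)$ gives the bound $\int_0^{e^*}b\,\Theta\,\omega(b)(\partial_b\Psi_{j,x,b})^2db$. We substitute this in \eqref{PI}, and use \eqref{deriv} and the Mecke formula, to obtain
\begin{equation}\label{chain}
\Var f(\Phi)\leq\E[f'(\Phi)^2\,\Gamma].
\end{equation}

The passage to higher moments is standard (cf.\ \cite{AS}). Put $a_p:=\|\Phi-\E\Phi\|_p$ and $b_p:=\|\Gamma^{1/2}\|_p$. Taking $f(y)=y$ gives $a_2\leq b_2$. For $p\geq4$ take $f(y)=|y-\E\Phi|^{p/2}$. H\"older's inequality yields
$$
a_p^p\leq a_{p/2}^p+\tfrac14p^2a_p^{p-2}b_p^2,\qquad\mbox{whence}\qquad a_p^2\leq a_{p/2}^2+\tfrac14p^2b_p^2 .
$$
Since $b_p$ is non-decreasing, iteration gives $a_p^2\leq p^2b_p^2/3$. \qed

\noindent{\bf 4.4. Comparison with the energy.}
The point of the next estimate is that the exponent of $Z$ is less than $2$.

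\begin{lemm}\label{key}
Almost surely, $\Gamma\leq C\,U^5Z^{3/2}\,(\En+|\nu|^2)$.
\end{lemm}

\noindent{\em Proof.} For $v\in V_j$ put $d_v:=\frac12\min(X_v,Y_v,1/k_j)$, so that $\omega_v\leq200\,Ud_v$. Lemmas \ref{thick} and \ref{theta} give
\begin{equation}\label{weights}
e_v\Theta_v\omega_v\leq CU^3m_j^3d_v\leq CU^3Z^{3/2}d_v .
\end{equation}
For fixed $j$, the intervals $J_v:=(v-d_v,v+d_v)$, $v\in V_j$, are disjoint in $\T$.

Suppose that $j>U$ and $v\in V_j$. Apply (R2) with $k=k_j$. There is $i\in[j-U,j-1]$ such that $\eta_i$ has no point of height at most $k_j$ whose site is within $1/k_j$ of $v$. The vertices of $h_i$ have height at most $k_i\leq k_j$, so none of them lies in $J_v$. Thus $G_i$ is constant on $J_v$. On the other hand, $G_j$ is constant on each half of $J_v$ and jumps by $\nu_j(v)$ at $v$. Therefore
$$
d_v\,\nu_j(v)^2\leq2\int_{J_v}(G_j-G_i)^2\leq2U\sum_{l=j-U}^{j-1}\int_{J_v}(G_{l+1}-G_l)^2 .
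$$
Summing over $v\in V_j$ and then over $U<j\leq t$ gives a total of at most $2U^2\En$. For each $j\leq U$ we simply use $\sum_vd_v\nu_j(v)^2\leq|\nu_j|^2\leq|\nu|^2$. Combining these bounds with \eqref{weights} proves the lemma. \qed

\section{Proofs of Theorems \ref{Th4}, \ref{Th1} and \ref{Th2}}

\noindent{\bf 5.1. Proof of Theorem \ref{Th4}.}
Let $p\geq\log N$ be a power of $2$. By translation invariance the increment $h_t(i+1)-h_t(i)$ has mean zero. Lemmas \ref{energy}(a), \ref{poinc} and \ref{key}, followed by H\"older's inequality and \eqref{U}, give
$$
\|h_t(i+1)-h_t(i)\|_p\leq Cp\,\|U^{5/2}Z^{3/4}\|_p\leq Cp\,\|U^{5/2}\|_{4p}\|Z\|_p^{3/4}\leq Cp^{7/2}\|Z\|_p^{3/4}.
$$
Since $h_t''\geq-40$, we have $Z\leq C+\max|h_t(i+1)-h_t(i)|$, where the maximum is over $t\leq T$ and integers $0\leq i<N$. There are at most $N^4$ terms, and $N^{4/p}\leq e^4$. Hence
$$
\|Z\|_p\leq C+Cp^{7/2}\|Z\|_p^{3/4}.
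$$
As $1\leq Z\leq1+40N$, we may divide by $\|Z\|_p^{3/4}$ and conclude that
\begin{equation}\label{Z}
\|Z\|_p\leq Cp^{14}.
\end{equation}
Now apply Lemmas \ref{energy}(b), \ref{poinc} and \ref{key} with $\nu=\delta_x$. Using \eqref{U} and \eqref{Z} we get
\begin{equation}\label{mom}
\|h_t(x)-\E h_t(0)\|_p\leq Cp\,\|U^{5/2}Z^{7/4}\|_p\,(t^{1/2}+t/N)^{1/2}\leq Cp^{28}(t^{1/2}+t/N)^{1/2}.
\end{equation}

Choose $p\in[(\log N)^2,2(\log N)^2]$. By Markov's inequality, a random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. Thus \eqref{U}, \eqref{Z} and Lemma \ref{thick} give \eqref{gen1}, and also the upper bound in \eqref{gen3}. Likewise \eqref{mom} and a union bound give \eqref{gen2} for integer $x$. The slope bound extends it to all $x$.

It remains to prove the lower bound in \eqref{gen3}. W.o.p.\ all edges have length at most $\ell:=(\log N)^C$. With probability at least $e^{-80}$ the process $\eta_t$ has no point in $[-\ell,\ell]\times(0,1/\ell]$. When both events occur, $h_t-h_{t-1}\geq1/\ell$ at both endpoints of the edge of $h_t$ containing $0$. The function $h_t-h_{t-1}$ is concave on this edge, since $h_t''=-\ka_t\leq h_{t-1}''$ there. Hence $\E[h_t(0)-h_{t-1}(0)]\geq c/\ell$. \qed

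\noindent{\bf 5.2. Crossing an annulus.}
By scaling it suffices to study $\P\cap B_R$ with $R:=\la^{1/2}$. Put $\La:=\log R$ and $D^\rho(z):=D(z,\P\cap B_\rho)$. We often use the elementary facts
\begin{equation}\label{mono}
\X\subset\Y\ \Rightarrow\ K_j(\X)\subset K_j(\Y),\qquad K_{j+i}(\X)=K_i(\X\cap\inte K_j(\X)).
\end{equation}
The following cap argument converts distances into numbers of layers.

\begin{lemm}\label{caps}
W.o.p.\ the following hold for all $\rho\leq2R$ and $j\geq0$.

\noindent(a) If $K_j^\rho\subset B_r$ with $2R^{1/10}\leq r\leq2R$, and if $0<s\leq r/2$, then $K_{j+i}^\rho\subset B_{r-s}$ for all $i\geq2\La^2(sr^{1/3}+1)$.

\noindent(b) If $K_j^\rho$ contains a disc of radius $r\geq R^{1/10}$, then $K_{j+1}^\rho$ contains the concentric disc of radius $r-\La^2r^{-1/3}$.
\end{lemm}

\noindent{\em Proof.} Consider the discs contained in $B_{2R}$ having radius $r\geq R^{1/10}$. A cap of height $r^{-1/3}$ has area $O(1)$, and a cap of height $\La^2r^{-1/3}$ has area at least $c\La^3$. Round the center, the radius and the direction to multiples of $R^{-3}$. Each cap of the first kind is then contained in one of $R^{O(1)}$ fixed sets of area $O(1)$. Each cap of the second kind has in its interior one of $R^{O(1)}$ fixed sets of area at least $c\La^3$. So w.o.p.\ every cap of the first kind contains fewer than $\La^2$ points of $\P$, and every cap of the second kind contains a point of $\P$ in its interior.

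The latter property gives (b). For (a), note that a hull which meets a half-plane has a vertex in it, and that different layers have different vertices. Hence if $K_j^\rho\subset B_r$, then after $\lceil\La^2\rceil$ further steps the hull misses every cap of $B_r$ of height $r^{-1/3}$. Repeating this at most $sr^{1/3}+1$ times gives (a). \qed

\noindent{\bf 5.3. Proof of the upper bounds in Theorem \ref{Th1}.}
Let $R^{1/8}\leq\rho\leq R$, and work on the events of Lemmas \ref{block} and \ref{caps}. They hold w.o.p.\ in terms of $R$. For $q\rho\leq r\leq\rho$ put $\tau_\rho(r):=\max\{j:r_j\geq r\}\leq T-1$. We claim that
\begin{equation}\label{ann}
|D^\rho(z)-\tau_\rho(|z|)|\leq(1+\tau_\rho(|z|))^{1/4}\La^C\leq\rho^{1/3}\La^{C},\qquad q\rho\leq|z|\leq\rho .
\end{equation}
Write $r:=|z|$, $j:=\tau_\rho(r)$ and $s:=s_{j+1}$. By Lemma \ref{caps}(a) there is an integer $i\leq(1+j)^{1/4}\La^C$ such that any hull contained in $B_{r+2s}$ is contained in $B_{r-2s}$ after $i$ further steps.

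Since $r_{j+1}<r$, we have $K^\rho_{j+1}\subset B_{r+s}$. So $z\notin K^\rho_{j+1+i}$, and $D^\rho(z)\leq j+i$. Next suppose that $j>i$ and $z\notin K^\rho_{j-i}$. Then $r_{j-i}-s<r$, so $K^\rho_{j-i}\subset B_{r+2s}$ and $K_j^\rho\subset B_{r-2s}$. This contradicts $K_j^\rho\supset B_{r-s}$. Thus $D^\rho(z)\geq j-i$, and \eqref{ann} follows.

We now join consecutive annuli. Put
$$
a:=\min_{|y|=q\rho}D^\rho(y),\qquad b:=\max_{|y|\geq q\rho}D^\rho(y).
$$
Then $K^\rho_a\supset B_{q\rho}\supset K^\rho_{b+1}$. Almost surely $\P$ has no point on the circle of radius $q\rho$, so \eqref{mono} yields
$$
a+D^{q\rho}(z)\leq D^\rho(z)\leq b+D^{q\rho}(z),\qquad z\in B_{q\rho}.
$$
By \eqref{ann} and the monotonicity of $\tau_\rho$, both $a$ and $b$ are within $\rho^{1/3}\La^C$ of $\tau_\rho(q\rho)$. Apply this with $\rho=R,qR,q^2R,\ldots$, stopping when the radius falls below $R^{1/8}$. There are $O(\La)$ steps. W.o.p.\ the remaining disc contains at most $4R^{1/4}$ points, and hence at most that many layers.

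Adding the errors, we obtain a deterministic non-increasing function $\sigma$ on $[0,R]$, equal to $\tau_R$ on $(qR,R]$, such that w.o.p.
\begin{equation}\label{sigma}
\sup_{z\in B_R}|D^R(z)-\sigma(|z|)|\leq R^{1/3}\La^C .
\end{equation}
On $[0,qR]$ we have $\sigma\geq\tau_R(qR)\geq R^{4/3}\La^{-C}$. Together with \eqref{ann} for $\rho=R$, this shows that w.o.p.
\begin{equation}\label{sigma2}
|D^R(z)-\sigma(|z|)|\leq(1+\sigma(|z|))^{1/4}\La^C,\qquad z\in B_R .
\end{equation}
Maximizing over $z$ in \eqref{sigma} gives $|L(\P\cap B_R)-\sigma(0)|\leq R^{1/3}\La^C$.

The depth never exceeds the number of sample points. By the Cauchy--Schwarz inequality, the exceptional events therefore contribute $o(1)$ to all first and second moments. So we may replace $\sigma(|z|)$ by $\E D^R(z)$ in \eqref{sigma2}, and $\sigma(0)$ by $\E L(\P\cap B_R)$, after increasing $C$. Since $R^{1/3}=\la^{1/6}$, all upper bounds in Theorem \ref{Th1} follow. \qed

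\noindent{\bf 5.4. Proof of the lower bound in \eqref{main1}.}
Put $m:=\lfloor R^{1/3}\La^{-2}\rfloor$. By Lemma \ref{caps}(b), w.o.p.\ $K_m^{R+1}\supset B_R$. Hence, by \eqref{mono},
$$
\E L(\P\cap B_{R+1})-\E L(\P\cap B_R)\geq m/2
$$
for large $R$. By scaling, $L(\P\cap B_{R+1})$ is distributed as the number of layers of a Poisson process of intensity $\beta:=(1+1/R)^2$ in $B_R$. The density $W$ of this process with respect to $\P\cap B_R$ satisfies $\E W^2=\exp(\pi R^2(\beta-1)^2)\leq e^{9\pi}$. As in the Cram\'er--Rao inequality,
$$
m/2\leq\Cov(L(\P\cap B_R),W)\leq C\,(\Var L_\la)^{1/2}.
$$
Thus $\Var L_\la\geq c\la^{1/3}(\log\la)^{-4}$. \qed

\noindent{\bf 5.5. Proof of Theorem \ref{Th2}.}
Let $\Delta$ be the right-hand side of \eqref{sigma}, rounded up. If $K_j^R$ has a point at distance $r$ from the origin, then \eqref{sigma} shows that $D^R\geq j-2\Delta$ on the whole circle of radius $r$. So $K^R_{\max(j-2\Delta,0)}\supset B_r$. In each application of Lemma \ref{caps}(b), the $4/3$th power of the radius decreases by at most $2\La^2$. Hence $K_j^R$ contains the centered disc of radius $(r^{4/3}-4\Delta\La^2)^{3/4}$, provided that $r^{4/3}\geq4\Delta\La^2+R^{2/15}$. Since $4\Delta\La^2+R^{2/15}\leq R^{1/3}\La^C$, scaling by $1/R$ finishes the proof. \qed

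\section{Proof of Theorem \ref{Th3}}

We take the points in $B_R$, where $\pi R^2=n$, and keep the notation $\La=\log R$. For $n-n^{1/2}\leq n'\leq n$, the process $\P$ has exactly $n'$ points in $B_R$ with probability at least $cn^{-1/2}$. Conditioning on this event preserves overwhelming probability. So Lemma \ref{caps} for $\rho=R$, the bounds \eqref{sigma} and \eqref{sigma2}, and Theorem \ref{Th2} all hold for $\X_{n'}$. This proves Theorem \ref{Th3} except for the variance lower bound.

For the lower bound we move some points towards the center, where they have a larger effect. Let $A$ be a large constant to be chosen, and put
$$
\rho:=R\La^{-A},\qquad k:=\lfloor\rho\rfloor,\qquad n':=n-k .
$$
Let $\Y$ consist of $k$ i.i.d.\ uniform points in $B_\rho$, independent of $\X_{n'}$.

\begin{lemm}\label{remove}
For large $n$ we have $\E L(\X_n)-\E L(\X_{n'})\leq CR^{1/3}\La^{2-A}$.
\end{lemm}

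\noindent{\em Proof.} Let $\X'$ consist of the $n'$ points of $\X_n$ nearest to the origin. Given the distance to the next point, $\X'$ is a uniform sample in a disc. So $\E L(\X')=\E L(\X_{n'})$. Put $s:=k/R$. The annulus $B_R\setminus B_{R-s}$ has area at least $\pi k$, so w.o.p.\ it contains at least $k$ points, and then $\X_n\cap B_{R-s}\subset\X'$. By Lemma \ref{caps}(a) and \eqref{mono}, w.o.p.\ $L(\X_n)\leq L(\X')+C\La^2(sR^{1/3}+1)$. Take expectations. \qed

\begin{lemm}\label{add}
There is a constant $C_0$, independent of $A$, such that for large $n$
$$
\E L(\X_{n'}\cup\Y)-\E L(\X_{n'})\geq cR^{1/3}\La^{-4A/9-C_0}.
$$
\end{lemm}

\noindent{\em Proof.} Let $j^*$ be the first index for which $K:=K_{j^*}(\X_{n'})$ is contained in $B_\rho$. Apply Theorem \ref{Th2} to the preceding hull and then Lemma \ref{caps}(b). We find that w.o.p.
\begin{equation}\label{round}
B_{\rho-H}\subset K\subset B_\rho,\qquad H:=\La^{A/3+C}.
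\end{equation}
W.o.p.\ the number $b$ of points of $\X_{n'}$ interior to $K$ lies in $[3\rho^2,4\rho^2]$, and at least $k':=\lfloor k/2\rfloor$ points of $\Y$ are interior to $K$. Given the first $j^*$ layers of $\X_{n'}$ and the number of points of $\Y$ in $K$, all these points are i.i.d.\ uniform in $K$. By \eqref{mono},
$$
L(\X_{n'})=j^*+L(\X_{n'}\cap\inte K),\qquad L(\X_{n'}\cup\Y)\geq j^*+L((\X_{n'}\cup\Y)\cap\inte K).
$$
Let $l_i(K)$ be the mean number of layers of $i$ uniform points in $K$. It is non-decreasing in $i$ and invariant under homotheties. It suffices to prove that, uniformly in deterministic $K$ satisfying \eqref{round} and in $b\in[3\rho^2,4\rho^2]$,
\begin{equation}\label{gain}
l_{b+k'}(K)\geq l_b(K)+c(\rho/H)^{1/3}\La^{-2}.
\end{equation}
Indeed, $(\rho/H)^{1/3}=R^{1/3}\La^{-4A/9-C}$.

Take $b+k'$ uniform points in $K$ and put $\delta:=1/(100\rho)$. The mean number of points outside $(1-\delta)K$ is at most $\rho/10$. So w.o.p.\ at least $b$ points are interior to $(1-\delta)K$.

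For $y\in\partial K$ and $\alpha:=1/(200H)$, the disc $(1-\alpha)y+\alpha B_{\rho-H}$ is contained in $K$ and has radius at least $\rho/(400H)$. The point $(1-\delta)y$ lies in this disc, and its distance to the boundary is at least
$$
\alpha(\rho-H)-(\alpha-\delta)\rho=1/200 .
$$
The sample has at least $1/2$ point per unit area on average, so the proof of Lemma \ref{caps}(b) applies to it without change. Hence w.o.p.\ its $m$th hull contains all the points $(1-\delta)y$, and thus contains $(1-\delta)K$, for $m:=\lfloor c(\rho/H)^{1/3}\La^{-2}\rfloor$.

By \eqref{mono}, the number of layers is then at least $m$ plus the number of layers of the points interior to $(1-\delta)K$. Given their number, these points are uniform in $(1-\delta)K$. Taking expectations gives $l_{b+k'}(K)\geq m+l_b(K)-o(1)$, which is \eqref{gain}. \qed

Fix $A$ so large that $4A/9+C_0<A-2$. Lemmas \ref{remove} and \ref{add} give
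\begin{equation}\label{diff}
\E L(\X_{n'}\cup\Y)-\E L(\X_n)\geq R^{1/3}\La^{-C}.
\end{equation}
Put $p:=\rho^2/R^2$. When listed in random order, the points of $\X_{n'}\cup\Y$ have density
$$
W(x_1,\ldots,x_n):=\binom nk^{-1}\sum_{|S|=k}p^{-k}\,{\bf 1}(x_i\in B_\rho\mbox{ for all }i\in S)
$$
with respect to $n$ uniform points. Let $S,S'$ be independent uniform $k$-subsets of $\{1,\ldots,n\}$. A given set of $i$ indices is contained in $S'$ with probability at most $(k/n)^i$. Therefore
$$
\E W^2=\E p^{-|S\cap S'|}\leq\Big(1+\frac k{np}\Big)^k\leq\exp\Big(\frac{k^2}{\pi\rho^2}\Big)\leq e .
$$
The left-hand side of \eqref{diff} equals $\Cov(L(\X_n),W)$, which is at most $(e\,\Var L(\X_n))^{1/2}$. Thus $\Var L(\X_n)\geq n^{1/3}(\log n)^{-C}$, and Theorem \ref{Th3} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AS} S. Aida and D. Stroock (1994), Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities, {\em Math. Res. Lett.} {\bf 1}, 75--86.

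\bibitem{AG} A. Asselah and A. Gaudilli\`ere (2013), From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models, {\em Ann. Probab.} {\bf 41}, 1115--1159.

\bibitem{Bar} V. Barnett (1976), The ordering of multivariate data, {\em J. Roy. Statist. Soc. Ser. A} {\bf 139}, 318--355.

\bibitem{CS} J. Calder and C. K. Smart (2020), The limit shape of convex hull peeling, {\em Duke Math. J.} {\bf 169}, 2079--2124.

\bibitem{CQ} P. Calka and G. Quilan (2023), Limit theory for the first layers of the random convex hull peeling in the unit ball, {\em Probab. Theory Related Fields} {\bf 187}, 1037--1091.

\bibitem{CSY} P. Calka, T. Schreiber and J. E. Yukich (2013), Brownian limits, local limits and variance asymptotics for convex hulls in the ball, {\em Ann. Probab.} {\bf 41}, 50--108.

\bibitem{CY} P. Calka and J. E. Yukich (2014), Variance asymptotics for random polytopes in smooth convex bodies, {\em Probab. Theory Related Fields} {\bf 158}, 435--463.

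\bibitem{Ch} S. Chatterjee (2023), Superconcentration in surface growth, {\em Random Structures Algorithms} {\bf 62}, 304--334.

\bibitem{Da} K. Dalal (2004), Counting the onion, {\em Random Structures Algorithms} {\bf 24}, 155--165.

\bibitem{EW} S. F. Edwards and D. R. Wilkinson (1982), The surface statistics of a granular aggregate, {\em Proc. Roy. Soc. London Ser. A} {\bf 381}, 17--31.

\bibitem{Gr} P. Groeneboom (1988), Limit theorems for convex hulls, {\em Probab. Theory Related Fields} {\bf 79}, 327--368.

\bibitem{JLS} D. Jerison, L. Levine and S. Sheffield (2012), Logarithmic fluctuations for internal DLA, {\em J. Amer. Math. Soc.} {\bf 25}, 271--301.

\bibitem{LP} G. Last and M. Penrose (2018), {\em Lectures on the Poisson Process}, Cambridge University Press.

\bibitem{RS} A. R\'enyi and R. Sulanke (1963), \"Uber die konvexe H\"ulle von $n$ zuf\"allig gew\"ahlten Punkten, {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete} {\bf 2}, 75--84.

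\end{thebibliography}

\end{document}
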